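\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Reduced symplectic webs on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify reduced $\Sp(2n)$-webs on every compact oriented surface, for every $n$. The multicurves with no $n+1$ pairwise crossing strands in the universal cover give a linear basis of the coordinate ring of the $\Sp(2n)$ character variety. For $n=1$ this is the basis of simple multicurves. The basis is permuted by the mapping class group, and for surfaces with boundary it has a version over $\Z$.

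As a consequence we obtain an explicit basis, over $\Z$, of the ring of conjugation invariants of any number of $n\times n$ matrices.
\end{abstract}

\section{Introduction}

Let $\Sigma$ be a compact connected oriented surface, other than the sphere or the disk, with fundamental group $\pi$. Let $\A_n(\Sigma)$ be the ring of conjugation invariant functions on the scheme $\mathrm{Hom}(\pi,\Sp(2n,\C))$. The trace of a closed $\Sp(2n)$-web on $\Sigma$, as a function of a flat connection, is an element of $\A_n(\Sigma)$.

A \emph{loop} on $\Sigma$ is a nontrivial conjugacy class of $\pi$, taken up to inversion. Every loop is uniquely a power $\gamma^k$, $k\ge1$, of a primitive loop $\gamma$. A \emph{multicurve} is a finite multiset $c=\{\gamma_1^{k_1},\dots,\gamma_l^{k_l}\}$ of loops, which may cross themselves and each other. Its \emph{trace} is the function
$$\Tr(c)(\rho)=\prod_i\tr\big(\rho(\gamma_i)^{k_i}\big).$$

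Give $\Sigma$ a metric of constant curvature with geodesic boundary, and represent each primitive loop by one closed geodesic. The \emph{lines} of $c$ are the lifts of the geodesics $\gamma_i$ to the universal cover. The \emph{width} $r(s)=r(\gamma)$ of a line $s$ over $\gamma$ is the largest $k$ such that $\gamma^k\in c$. (One should picture $\gamma^k$ as $k$ strands which run along $\gamma$ and all cross each other.) A \emph{clique} is a set of pairwise crossing lines of $c$, and its width is the sum of their widths.

\begin{defn}
A multicurve is \emph{reduced}, for $\Sp(2n)$, if all its cliques have width at most $n$.
\end{defn}

\begin{thm}\label{main}
For every $n\ge1$ and every $\Sigma$, closed or with boundary, the traces of the reduced multicurves form a basis of $\A_n(\Sigma)$.
\end{thm}

Being reduced does not depend on the metric, so the mapping class group permutes this basis. For $n=1$ the reduced multicurves are the simple ones. On the annulus they are the unions of loops winding at most $n$ times, and we recover the classification of Kenyon and Wu \cite{KW}. The proof is in Sections \ref{reduction} and \ref{colorings} for surfaces with boundary, and in Section \ref{closed} for closed surfaces.

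\subsection{Integrality and multiwebs}

Replacing each component $\gamma^k$ by the $k$-loop of \cite{KW} along $\gamma$ gives the function
$$E(c)(\rho)=\prod_i\tr\big(\textstyle\bigwedge^{k_i}\rho(\gamma_i)\big).$$

\begin{thm}\label{integral}
Suppose $\Sigma$ has boundary, so that $\pi$ is free of some rank $d$. The functions $E(c)$, for $c$ reduced, are linearly independent on $\Sp(2n,\F)^d$ for every algebraically closed field $\F$. They form a $\Z$-basis of the ring of invariant functions on $\Sp(2n,\C)^d$ which are integer polynomials in the matrix entries.
\end{thm}

The trace of a $2n$-multiweb in a graph on $\Sigma$, for a flat connection, is such a function. So every multiweb is a unique integer combination of reduced multicurves. In particular, for a graph in any multiply connected planar domain, the Pfaffian of \cite{KW}, which is the sum of all multiweb traces up to sign, has a unique expansion $\sum_cC_cE(c)$ with $c$ reduced and $C_c\in\Z$.

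\subsection{Invariants of matrices}

A \emph{necklace} is a word in the letters $1,\dots,d$ up to rotation. Let $c=\{w_1^{k_1},\dots,w_l^{k_l}\}$ be a multiset of necklaces, with each $w_i$ primitive. For $n\times n$ matrices $A=(A_1,\dots,A_d)$ put
$$\Tr(c)=\prod_i\tr\big(w_i(A)^{k_i}\big),\qquad E(c)=\prod_i\tr\big(\textstyle\bigwedge^{k_i}w_i(A)\big).$$
Each rotation $a_1\dots a_L$ of a word $w$ among the $w_i$ has a \emph{future} $(a_1\dots a_L)^\infty$ and a \emph{past} $(a_L\dots a_1)^\infty$. Its width is the largest $k$ with $w^k\in c$. Call $c$ \emph{reduced} if every sequence of such rotations, with futures strictly increasing and pasts strictly decreasing in lexicographic order, has total width at most $n$.

\begin{thm}\label{matrices}
The $E(c)$, for $c$ reduced, form a basis of the ring of polynomial invariants of $d$ matrices of size $n$ under simultaneous conjugation, over $\Z$ and over every infinite field. In characteristic zero so do the $\Tr(c)$.
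\end{thm}

For example, there are ten products of traces of degree two in each of $A_1,A_2$. For $n=3$ the only one which is not reduced is $\tr(A_1A_2A_1A_2)$. The theorem is proved in Section \ref{matrixsection}.

\section{A history of web bases}

The simple multicurves form a basis of the functions on the $\SL(2)$ character variety of a surface. This comes from the work of Bullock \cite{Bul} and Przytycki and Sikora \cite{PS} on the Kauffman bracket; Charles and March\'e \cite{CM} gave a direct proof by leading coefficients.

In rank two, Kuperberg \cite{Kup} found bases of webs in a disk by forbidding small faces, and Sikora and Westbury \cite{SW} extended them to surfaces. See \cite{ISY} for coordinates on these webs in the case of $\Sp(4)$. Kenyon and Wu \cite{KW} listed the reduced $\Sp(4)$-webs on the annulus, torus and pair of pants, and treated the annulus for all $n$. For punctured surfaces there are bases in any rank coming from spin networks, or from the affine Grassmannian \cite{GS}, but they are not given by curves on the surface.

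Web bases in higher rank have mostly been studied in the disk; see \cite{GPPSS} for $\SL(4)$ and \cite{BER} for a recent account of the problem. For tensor powers of the defining representation of $\Sp(2n)$, the matchings with no $n+1$ pairwise crossing chords give a basis of invariants \cite{RW,BERT}. Jonsson and Welker \cite{JW} proved the corresponding statement for Pfaffian ideals, and this is an input to our proof. Its relation with cuts of the circle appears in \cite{CS}. The condition of having no $n+1$ pairwise crossing lifts was considered for arcs on surfaces by Lepoutre and Pilaud \cite{Lep}.

Generators and relations for matrix invariants are due to Procesi \cite{Pro} and Razmyslov \cite{Raz}, and generators in positive characteristic to Donkin \cite{Don}. Raghavan, Samuel and Subrahmanyam \cite{RSS} showed that permutations without long decreasing subsequences give a basis of the multilinear invariants and a spanning set in general. We know of no earlier basis of products of traces for all $n$ and $d$.

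Several familiar devices are used below. We view cliques as pseudolines in the M\"obius strip of chords, as in \cite{PP}. We order lines using an invariant order of the free group; compare \cite{ADS}. Our heights are the levels of Viennot's shadow construction, and Lemma \ref{monge} is the path crossing argument of last passage percolation.

\section{Lines, chords, traces}

\subsection{Traces}\label{traces}

Let $M(\Sigma)$ be the complex vector space with basis the multicurves, and let $I(\Sigma)$ be the kernel of $\Tr:M(\Sigma)\to\A_n(\Sigma)$. A contractible component is understood to be the scalar $2n$. An inclusion of surfaces then induces a map on $M$ which respects $I$.

Let $J$ be the matrix of the symplectic form and put $X^*=J^{-1}X^tJ$, so that $g^*=g^{-1}$ on $\Sp(2n)$. By \cite{Pro}, the $\Sp(2n)$-invariant polynomials in matrices $X_i$ are generated by the traces of words in the $X_i,X_i^*$, and these words span the equivariant matrix-valued polynomials over the invariants. As $\Sp(2n)$ is reductive, it follows that $\Tr$ is onto.

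\begin{lemma}\label{fill}
If $\Sigma$ is closed and $\Sigma'$ is $\Sigma$ minus a disk, then $I(\Sigma')\to I(\Sigma)$ is onto.
\end{lemma}

\begin{proof}
Let $\delta$ be the boundary word. The representations of $\pi$ are cut out by the entries of $\rho(\delta)-1$. By averaging, an invariant in this ideal has the form $\tr(\Phi\cdot(\rho(\delta)-1))$ with $\Phi$ equivariant. So it is a combination of functions $\Tr(c)(\tr\rho(w\delta)-\tr\rho(w))$, which are traces of elements of the kernel of $M(\Sigma')\to M(\Sigma)$. Any lift of an element of $I(\Sigma)$ can therefore be corrected to lie in $I(\Sigma')$.
\end{proof}

Take $N>n$ closed paths with a common basepoint. A perfect matching $\sigma$ of their $2N$ ends joins them into a family $c_\sigma$ of closed paths; let $|c_\sigma|$ be their number, counting contractible ones. The \emph{Pfaffian relation} \cite{Pro,RW} is
\begin{equation}\label{pf}
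\sum_\sigma(-1)^{|c_\sigma|}\,\Tr(c_\sigma)=0.
\end{equation}
To see the signs, regard $\C^{2n}$ as an odd superspace. The symplectic form is then supersymmetric, a closed path evaluates to its supertrace $-\tr$, and the sum over matchings is an alternating form in $2N>2n$ vectors.

For a multicurve $c$ and a primitive $\gamma$, the exponents of the components $\gamma^k$ of $c$ form a partition $\lambda^\gamma$, with largest part $r(\gamma)$. Its size is the \emph{mass} of $\gamma$, and of each line over $\gamma$. The functions $\Tr(c)$ and $E(c)$ are products of power sums $p_{\lambda^\gamma}$ and of elementary symmetric functions $e_{\lambda^\gamma}$ of eigenvalues. Since $\C[p_1,\dots,p_r]=\C[e_1,\dots,e_r]$, as $c$ runs over the reduced multicurves with given masses, the $\Tr(c)$ and the $E(c)$ span the same space. So we may use either family to prove Theorem \ref{main}.

\subsection{Polygons and chords}

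From here to the end of Section \ref{colorings}, $\Sigma$ has boundary. Cut it along $d$ disjoint arcs into a disk, \emph{the polygon}. The polygon has $2d$ disjoint \emph{sides}, with side $j$ glued to side $\bar\jmath$. Leaving through $j$ defines $g_j\in\pi$, with $g_{\bar\jmath}=g_j^{-1}$.

The universal cover $\tilde\Sigma$ is a tree of polygons. Adding the ends of the tree makes it a closed disk, whose boundary circle we orient counterclockwise. A line follows a periodic bi-infinite path in the tree, and we regard it as the chord joining its two ends. Distinct lines have no common endpoint and share finitely many polygons. They cross exactly when their endpoints alternate, and in that case they share a polygon. Finitely many pairwise intersecting subtrees have a common vertex, so \emph{every clique is finite, and its lines pass through a common polygon}.

The \emph{degree} of $c$ is the total mass of the lines through one polygon. It is the total length of the cyclically reduced words of $c$.

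A \emph{test chord} $\alpha$ joins two points of $\partial\tilde\Sigma$ which are not endpoints of sides. It passes through finitely many polygons. Let $i(c,\alpha)$ be the total mass of the lines of $c$ which cross $\alpha$. Write
$$c'\preceq c\quad\text{if}\quad i(c',\alpha)\le i(c,\alpha)\ \text{ for all test chords }\alpha.$$

\begin{lemma}\label{order}
If $c'\preceq c$ then $\deg c'\le\deg c$. If also $c\preceq c'$, then $c$ and $c'$ have the same masses.
\end{lemma}

\begin{proof}
For the first claim use test chords parallel to the sides. Next, if two sides $e,e'$ of $\tilde\Sigma$ have endpoints $x_1,x_2$ and $x_3,x_4$ in cyclic order, then the mass of the lines crossing both is
$$\tfrac12\big(i(c,x_1x_3)+i(c,x_2x_4)-i(c,x_2x_3)-i(c,x_4x_1)\big).$$
Given a line $s$, choose $e,e'$ so far apart on $s$ that no other line of $c$ or $c'$ crosses both.
\end{proof}

\section{The reduction}\label{reduction}

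\begin{prop}\label{reduce}
If $c$ is not reduced, then $\Tr(c)$ is a linear combination of traces $\Tr(c')$ with $c'\preceq c$, where each $c'$ having the same masses as $c$ has more components than $c$.
\end{prop}

By Lemma \ref{order} and induction, it follows that $\Tr(c)$ is a combination of traces of reduced multicurves $c'\preceq c$. In particular the reduced multicurves span $\A_n(\Sigma)$.

We will apply \eqref{pf} to a clique. A clique can share lines with its own translates, and so we first choose one which is consistently ordered with them.

\subsection{Choice of a clique}

The free group $\pi$ has a total order invariant under left and right multiplication. Represent each line by the generator of its stabilizer which is greater than $1$. This gives a $\pi$-invariant total order on the lines. Order the free abelian group on the lines lexicographically, by the coefficient of the greatest line which occurs, and identify a finite set of lines with the sum of its elements.

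Let $N>n$ be the maximal width of a clique of $c$. For each polygon $v$ of $\tilde\Sigma$, let $K_v$ be the least clique of width $N$ all of whose lines pass through $v$. Then $K_{gv}=gK_v$ for $g\in\pi$.

Identify the circle with $\R/\Z$. If $K_v$ has $k$ lines, lift their endpoints to an increasing sequence $(x_i)_{i\in\Z}$ with $x_{i+2k}=x_i+1$. Let $F_v:\R\to\R$ be the increasing function with $F_v(x_i)=x_{i+k}$ which is linear between these points.

\begin{lemma}\label{consistent}
Let $s\in K_v\cap K_w$ have endpoints $x<y<x+1$, and suppose that $v$ comes before $w$ as $s$ runs from $x$ to $y$. Then $F_v\ge F_w$ on $[x,y]$.
\end{lemma}

\begin{proof}
Each other line of $K_v$ or $K_w$ is a pair $(z,z')$ with $x<z<y<z'<x+1$, which lies on the graph of $F_v$ or $F_w$ respectively. Let $K^+$ consist of $s$ and those of these lines which lie on the graph of $\max(F_v,F_w)$. Define $K^-$ likewise with the minimum. Both graphs are strictly increasing, so $K^+$ and $K^-$ are cliques. Every line of $K_v\cup K_w$ belongs to at least one of them, and every line of $K_v\cap K_w$ to both. By maximality of $N$, both have width $N$ and
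\begin{equation}\label{exchange}
K^++K^-=K_v+K_w.
\end{equation}

We claim that all lines of $K^+$ pass through $v$. If not, some $t=(z,z')\in K_w$ with $z'\ge F_v(z)$ misses $v$. Let $U$ be the arc of the circle beyond the side of $v$ which faces $w$. It contains $y$ and both ends of $t$, but not $x$, so it contains $[z,z']$. No line of $K_v$ has both ends in $U$. Let $z_1<z<z_2$ be consecutive endpoints of $K_v$ in $[x,y]$. Then $F_v(z_1)<F_v(z)\le z'$. Also $z_2\in U$, so $F_v(z_2)\notin U$, which forces $F_v(z_2)>z'$. Thus the ends of $t$ lie in opposite gaps between the endpoints of $K_v$. So $t$ crosses every line of $K_v$, contradicting the maximality of $N$.

By symmetry all lines of $K^-$ pass through $w$. Hence $K^+\ge K_v$ and $K^-\ge K_w$, and \eqref{exchange} gives $K^+=K_v$ and $K^-=K_w$. This says that $F_v\ge F_w$ at every breakpoint of either function in $[x,y]$.
\end{proof}

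\subsection{Proof of Proposition \ref{reduce}}

Fix a polygon $o$. For each $\gamma$ with a line in $K_o$, choose one component $\gamma^{r(\gamma)}$ of $c$. The chosen components form a multicurve $c_0$. We leave the other components alone, so it suffices to treat $c_0$.

Each line of $K_o$ over $\gamma$ is one passage of $\gamma$ through the polygon, and $\gamma^{r(\gamma)}$ makes this passage $r(\gamma)$ times. Cut $c_0$ at all these passages, at the center of the polygon. We get $N$ closed paths, to which we apply \eqref{pf}.

We claim that $c_\sigma\preceq c_0$ for every $\sigma$. If $K_o$ is a single line over $\gamma$, then $c_\sigma$ consists of powers of $\gamma$, of total mass at most $N$, and this is clear. Suppose that $K_o$ has at least two lines.

Let $\alpha$ be a test chord with endpoints $f<f'<f+1$. Call the side of $\alpha$ bounded by $(f,f')$ its inside. Label a polygon $v$ \emph{in} if $F_v(f)<f'$, and \emph{out} otherwise. For a line $s$ of $c_0$, with endpoints $x<y$, consider the polygons $v$ such that $s\in K_v$.
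\begin{itemize}
\item If $f<x<y<f'$, then $F_v(f)<F_v(x)=y<f'$, so they are all in.
\item If $f'<x<y<f+1$, then $F_v(f)+1>F_v(y)=x+1$, so they are all out.
\item If $x<f<y<f'<x+1$, their label changes at most once along $s$, by Lemma \ref{consistent}.
\end{itemize}
The lifts of our $N$ paths are the segments between consecutive such polygons, with $r(s)$ copies of each segment of $s$. So at most $i(c_0,\alpha)$ of these segments have ends with different labels.

Only finitely many lines cross $\alpha$, and two lines share finitely many polygons. So for all but finitely many $v$, the polygon $v$ is disjoint from $\alpha$ and some line of $K_v$ does not cross $\alpha$. By the first two cases, the label of such a $v$ is the side of $\alpha$ on which it lies. Therefore each lift of a component of $c_\sigma$ whose ends are separated by $\alpha$ contains a segment where the label changes. These lifts use each segment at most once, so $i(c_\sigma,\alpha)\le i(c_0,\alpha)$, as claimed.

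If $c_\sigma$ has the same masses as $c_0$, then it has the same degree and hence no contractible component. As $c_0$ has just one component for each $\gamma$, either $c_\sigma=c_0$ or $c_\sigma$ has more components. The terms of \eqref{pf} with $c_\sigma=c_0$ all have the same sign, and there is at least one. So we can solve for $\Tr(c_0)$.\qed

\section{Colorings}\label{colorings}

To prove independence we attach a linear functional to each reduced multicurve, and show that the resulting matrix is triangular.

\subsection{Standard diagrams}

Let $B$ be the set of pairs $(j,a)$, where $j$ is a side of the polygon and $a\in\{1,\dots,n\}$ is a \emph{color}. Place $(j,1),\dots,(j,n)$ on side $j$ in counterclockwise order. Let $\Omega$ be an alternating $B\times B$ matrix of indeterminates. A monomial in its entries is, up to sign, a \emph{diagram}: a multiset of chords with endpoints in $B$. Chords with a common endpoint do not cross. A diagram is \emph{standard} if it has no $n+1$ pairwise crossing chords.

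We use the following theorem of Jonsson and Welker \cite[Theorem 2.1]{JW}. \emph{Over any field, there is a term order for which the initial ideal of the ideal of principal Pfaffians of size $2n+2$ of $\Omega$ is spanned by the nonstandard diagrams.} In particular the standard diagrams are a basis modulo these Pfaffians.

A \emph{cut} is a division of $B$ into two arcs. Among the matchings of $2n+2$ points of $B$, the one whose chords all cross has the largest possible number of chords across every cut, and each other matching has fewer across some cut. So repeated use of the Pfaffians expands any polynomial in standard diagrams, over $\Z$. Let $\phi_D(f)$ be the coefficient of the standard diagram $D$ in the expansion of $f$.

\begin{lemma}\label{standard}
Let $D$ be a standard diagram.
\begin{enumerate}
\item[(a)] If $D'$ is a diagram with $\phi_D(D')\ne0$, then $D$ and $D'$ have the same degree at each point, and $D'$ has at least as many chords as $D$ across each cut.
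\item[(b)] Divide $B$ into arcs, none of which contains both ends of a chord of $D$. Let $f\in\F[\Omega]$, with $\F$ algebraically closed, vanish on all alternating matrices of rank at most $2n$ whose diagonal blocks for these arcs are zero. Then $\phi_D(f)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the expansion procedure. For (b), let $\mathfrak a$ be the ideal generated by the Pfaffians and the variables in the diagonal blocks. A diagram has a chord inside an arc exactly when the number of chords leaving the arc is less than the sum of the degrees in it. So by (a), $\phi_D$ vanishes on $\mathfrak a$. This holds for every standard diagram with no chord inside an arc, so these diagrams are independent modulo $\mathfrak a$. All other diagrams lie in the initial ideal of $\mathfrak a$, and therefore they span it. This initial ideal is squarefree, so $\mathfrak a$ is radical, and $f\in\mathfrak a$ by the Nullstellensatz.
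\end{proof}

\subsection{Terms of top degree}\label{top}

Choose one side $j$ from each glued pair, write loops as cyclically reduced words, and replace $g_j^{-1}$ by $g_j^*$. Then $\Tr(c)$ and $E(c)$ become homogeneous polynomials of degree $\deg c$ in $d$ matrices.

For each of the $2d$ sides let $W_j$ be a $2n\times n$ matrix with $W_j^tJW_j=0$. For the chosen sides put
\begin{equation}\label{X}
X_j=W_jW_{\bar\jmath}^tJ,\qquad\text{so that}\qquad X_j^*=-W_{\bar\jmath}W_j^tJ.
\end{equation}
\emph{If a polynomial vanishes on $\Sp(2n,\F)^d$, then its part of top degree vanishes at $(X_j)$.} Indeed, by density we may assume that each $W_j$ has rank $n$. Then $X_j$ has Lagrangian kernel and image. Choosing Lagrangian complements, we find $Y_j$ such that $t^{-1}X_j+tY_j$ is symplectic for all $t\neq0$. Now take the leading coefficient in $t^{-1}$.

Let $\Omega_{jj'}$ be the $n\times n$ blocks of $\Omega$. For a primitive loop $\gamma=g_{j_1}\cdots g_{j_L}$ put
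$$Z_\gamma=\pm\,\Omega_{\bar\jmath_1j_2}\Omega_{\bar\jmath_2j_3}\cdots\Omega_{\bar\jmath_Lj_1},$$
with one minus sign for each inverse letter. Let $\overline{\Tr}(c)$ and $\overline E(c)$ be the polynomials in $\Z[\Omega]$ obtained by using $Z_\gamma$ in place of $\rho(\gamma)$. At $\Omega_{jj'}=W_j^tJW_{j'}$ they give the values of $\Tr(c)$ and $E(c)$ at $(X_j)$. Every alternating matrix of rank at most $2n$ with all $\Omega_{jj}=0$ arises in this way.

A \emph{coloring} of $c$ assigns a color to each passage of a component through a side. Each passage through the polygon then gives a chord on $B$, and these chords form the \emph{diagram of the coloring}. The polynomial $\overline{\Tr}(c)$ is a signed sum of the diagrams of all colorings. In $\tilde\Sigma$, a coloring gives a $\pi$-invariant family of \emph{colored lines}, as many over each line as its mass, and we see the same diagram in every polygon.

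\subsection{The height coloring}

Fix a reduced multicurve $c$. Enlarge both endpoints of each line $s$ to intervals, and replace $s$ by chords $(s,1),\dots,(s,r(s))$ whose endpoints occur in this counterclockwise order in both intervals. We call these chords \emph{strands}. The strands over $s$ cross each other. Since $c$ is reduced, no $n+1$ strands cross pairwise.

A side $e$ of $\tilde\Sigma$ divides the circle into two arcs. For chords $p,q$ crossing $e$, write $p<q$ if in each arc the endpoint of $p$ precedes that of $q$. This is a partial order, in which two chords are comparable exactly when they cross. For any chord $q$ crossing $e$, its \emph{height} $h_e(q)$ is the largest $k$ for which there is a chain $p_1<\dots<p_{k-1}<q$ with all the $p_i$ strands.

Color each strand $p$ at each side $e$ by $h_e(p)\in\{1,\dots,n\}$. This coloring is $\pi$-invariant. It has the form
$$h_e(s,b)=H_e(s)+b,$$
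where $H_e(s)=h_e(s,1)-1$. Given nonnegative integers $\mu=(\mu^\gamma_b)_{1\le b\le r(\gamma)}$, take $\mu^\gamma_b$ copies of each strand $(s,b)$ over $\gamma$, and let $D(\mu)$ be the diagram of these colored lines. It has no chord with both ends on the same side.

\begin{lemma}\label{compress}
The diagram $D(\mu)$ is standard.
\end{lemma}

\begin{proof}
Start with the strands through one polygon. Their endpoints lie in the arcs $U_j$ beyond the sides $j$. For one side $j$ after another, replace the ordered set $U_j$ by $\{1,\dots,n\}$, moving the end of each chord to its height at $j$. Endpoints may come to coincide, and $p<q$ always means strict inequality at both ends. It suffices to show that such a step preserves the maximal number of pairwise crossing chords, and the heights at the other sides. Chords which cross before the step still cross after it, so we must show that these numbers do not increase.

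For a chord with an end in $U_j$, let $x$ be that end, $y$ the other end, and $h$ its height at $j$, all before the step. Let $p_1,\dots,p_k$ be a chain at $j$ after the step, so that $h(p_i)$ and $y(p_i)$ are strictly increasing. We construct a chain $q_1<\dots<q_k=p_k$ before the step with
$$h(q_i)\ge h(p_i),\qquad y(q_i)\ge y(p_i).$$
Suppose that $q_{i+1}$ is given. If $x(p_i)<x(q_{i+1})$, put $q_i=p_i$. Otherwise choose $q_i<q_{i+1}$ of height $h(q_{i+1})-1\ge h(p_i)$. Then $x(q_i)<x(p_i)$, while the heights exclude $q_i<p_i$. So $y(q_i)\ge y(p_i)$, as required.

All the $y(q_i)$ lie between $y(p_1)$ and $y(p_k)$. So a chord with no end in $U_j$ which crosses all the $p_i$ also crosses all the $q_i$. Replacing the $p_i$ by the $q_i$ thus turns a pairwise crossing family after the step into one of the same size before it. If the family is a chain at another side $j'$, then the $y(q_i)$ lie in $U_{j'}$, and the new family is a chain at $j'$ with the same last element.
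\end{proof}

When chords cross a side we picture them going upwards. Of two disjoint chords, the left one has the earlier lower end and the later upper end.

\begin{lemma}\label{monge}
Let $p,q$ be disjoint chords which enter a polygon through $e$ and leave it through $e'$, with $p$ to the left of $q$. Then
$$h_e(p)-h_e(q)\le h_{e'}(p)-h_{e'}(q).$$
\end{lemma}

\begin{proof}
Let $U$ and $U'$ be the arcs beyond $e$ and $e'$. Let $X$ be $U$ together with the arc on the left between $e'$ and $e$, and let $Y$ be $U'$ together with the arc on the right. Regard $X$ and $Y$ as real intervals, with final segments $U$ and $U'$. The chains at $e$ ending in $p$ or $q$ are the chains in $U\times Y$ with that last element, for the product order. Likewise those at $e'$ are chains in $X\times U'$.

Draw an increasing polygonal path from the lower left corner of $U\times Y$ through a longest chain at $e$ ending in $p$. Draw another from the lower left corner of $X\times U'$ through a longest chain at $e'$ ending in $q$. The first path starts to the southeast of the second and ends to the northwest of it. So they meet, at a point less than both $p$ and $q$. Exchanging the parts after this point gives a chain at $e'$ ending in $p$ and a chain at $e$ ending in $q$, with the same total length as before.
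\end{proof}

\begin{lemma}\label{inject}
The diagram $D(\mu)$ determines $\mu$.
\end{lemma}

\begin{proof}
Draw the copies of each strand parallel to each other. The copies which enter a polygon at a given point of $B$ have the same height, so they are disjoint and ordered from left to right. If $p$ is to the left of $q$, then $p$ leaves through the same side as $q$ or through one further left. In the first case its height there is at least that of $q$, by Lemma \ref{monge}, and on an exit side the higher colors are on the left. So the exit points are weakly ordered from left to right.

Hence $D(\mu)$ determines the exit point of the $i$th copy from the left. The same argument applies backwards from that point, and copies with the same entry and exit points keep their order. So $D(\mu)$ also determines its position among the copies at the exit point. We can therefore follow each copy from polygon to polygon, and recover all the colored lines with their multiplicities. Different strands give different colored lines.
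\end{proof}

\subsection{Triangularity}

Let $\mu^\gamma$ be the partition conjugate to $\lambda^\gamma$; it has $r(\gamma)$ parts. Put $D=D(\mu)$ and $\phi_c=\phi_D$.

\begin{prop}\label{triangular}
Let $c'$ be any multicurve, with partitions $\nu^\gamma$.
\begin{enumerate}
\item[(a)] If $\phi_c(\overline E(c'))\ne0$, then $c\preceq c'$.
\item[(b)] If $c'$ has the same masses as $c$, then
$$\phi_c(\overline E(c'))=\pm\prod_\gamma\,[z^{\mu^\gamma}]\;e_{\nu^\gamma}(z_1,\dots,z_{r(\gamma)}),$$
where the bracket denotes the coefficient of a monomial.
\end{enumerate}
\end{prop}

Let $\alpha$ be a test chord, going upwards through polygons $v_0,\dots,v_k$ and sides $e_1,\dots,e_k$. Call a color \emph{low} at $e_i$ if it is less than $h_{e_i}(\alpha)$, and \emph{high} otherwise. Cut the copy of $B$ in each $v_i$ into a left and a right arc. The cut passes between the low and high colors on $e_i$ and on $e_{i+1}$; in $v_0$ and $v_k$ it passes through the endpoints of $\alpha$. Since colors are placed counterclockwise in each polygon, \emph{the low colors of $e_i$ are on the right in $v_{i-1}$ and on the left in $v_i$}.

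A colored line through $v_i$ \emph{stalls} there if its chord does not go across the cut. Suppose that it passes through $l\ge1$ of the polygons $v_i$. It switches between left and right at each of the $l-1$ sides between them, and in each polygon where it does not stall. So
\begin{equation}\label{parity}
\text{it crosses $\alpha$ if and only if its number of stalls is even.}
\end{equation}

\begin{lemma}\label{once}
With the height coloring, each strand stalls at most once.
\end{lemma}

\begin{proof}
We may assume that the strand $p$ crosses some $e_i$. If $p<\alpha$, then $p$ arrives from the left, is low at each $e_i$ which it crosses, and leaves to the right. So it never stalls. The case $p>\alpha$ is symmetric.

If $p$ is to the left of $\alpha$, then $h_{e_i}(p)-h_{e_i}(\alpha)$ is nondecreasing in $i$, by Lemma \ref{monge}. So all its low colors come before its high ones. Count its arrival from the left as low and its departure to the left as high. Then it stalls exactly where it changes from low to high. The case of $p$ to the right of $\alpha$ is symmetric.
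\end{proof}

\begin{proof}[Proof of Proposition \ref{triangular}]
By the change of basis in Section \ref{traces}, it suffices to prove both parts with $\overline{\Tr}$ and $p_\nu$ in place of $\overline E$ and $e_\nu$, with a sign depending only on $c$. Consider a coloring of $c'$ whose diagram $D'$ has $\phi_D(D')\ne0$.

(a) Fix $\alpha$. Let $S$ and $S'$ be the total numbers of stalls of the colored lines giving $D$ and $D'$. Let $T$ and $T'$ be the masses of the lines of $c$ and $c'$ which meet some $v_i$ but do not cross $\alpha$. By \eqref{parity}, Lemma \ref{standard}(a) and Lemma \ref{once},
\begin{equation}\label{stalls}
T'\le S'\le S=T.
\end{equation}
The mass of all lines meeting some $v_i$ is the sum of the masses through the $v_i$, minus the sum of the masses through the $e_i$. This is the same for $c$ and $c'$, because $D$ and $D'$ have the same degrees. So $i(c',\alpha)\ge i(c,\alpha)$.

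(b) Now $T'=T$, and \eqref{stalls} shows that a colored line of $c'$ which crosses $\alpha$ never stalls. Consider a colored line of $c'$ over $s$, and write its color at $e$ as $H_e(s)+b_e$. Put $r=r(s)$.

Fix $e$, and take the endpoints of $\alpha$ just before those of $s$, so close that $h_e(\alpha)=H_e(s)+1$. Our colored line arrives from the right and never stalls, so it is high at $e$. Thus $b_e\ge1$. Taking the endpoints just after those of $s$ gives $h_e(\alpha)=H_e(s)+r+1$, and in the same way $b_e\le r$.

We show next that $b_e$ is independent of $e$. For $1\le b<r$, let $\alpha$ be the chord with both endpoints between those of $(s,b)$ and $(s,b+1)$. It follows the infinite path of $s$, and the low colors at $e$ are those up to $H_e(s)+b$. The cuts are invariant under the stabilizer of $s$, so we can count stalls over one period. Again $S'\le S$. Both \eqref{parity} and Lemma \ref{once} apply to the lines other than $s$, and the strands over $s$ never stall. So $S$ is the mass, modulo the stabilizer, of the other lines which share a polygon with $s$ without crossing it. By \eqref{parity} these lines already contribute at least $S$ to $S'$. So our colored line never stalls, which means that $b_e\le b$ holds either for all $e$ or for none. As $b$ is arbitrary, $b_e$ is constant.

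We have shown that each component $\gamma^k$ of $c'$ is colored like one of the strands $(s,b)$ over $\gamma$. Let $z_{\gamma,b}$ be the term of $\tr Z_\gamma$ given by this strand. The sum of all such colorings is $\prod_\gamma p_{\nu^\gamma}(z_{\gamma,1},\dots,z_{\gamma,r(\gamma)})$. By Lemmas \ref{compress} and \ref{inject}, distinct monomials in the $z_{\gamma,b}$ are distinct standard diagrams, up to sign. So $\phi_D$ extracts the coefficient of $z^\mu$, up to a fixed sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integral}, and of Theorem \ref{main} for surfaces with boundary]
Suppose that a nontrivial combination $\sum a_cE(c)$ of reduced multicurves vanishes on $\Sp(2n,\F)^d$. Among the terms of top degree, choose $c$ whose masses are maximal for $\preceq$. Among the terms with these masses, choose $c$ with $(\lambda^\gamma)$ minimal for the product of the dominance orders. By Section \ref{top} and Lemma \ref{standard}(b),
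$$\sum_{\deg c'=\deg c}a_{c'}\,\phi_c(\overline E(c'))=0.$$
If $\mu$ is conjugate to $\lambda$, then $[z^\mu]e_\nu$ is zero unless $\lambda$ dominates $\nu$, and is $1$ for $\nu=\lambda$ \cite[I.6]{Mac}. So by Proposition \ref{triangular} the sum is $\pm a_c$, a contradiction. Together with Proposition \ref{reduce} this proves Theorem \ref{main} when $\Sigma$ has boundary.

An integral invariant is now a rational combination of the reduced $E(c)$. If a prime $p$ divided the least common denominator, clearing it would give a nontrivial relation in characteristic $p$, since $\Sp(2n)$ is smooth over $\Z$. So the coefficients are integers.
\end{proof}

\section{Closed surfaces}\label{closed}

The \emph{length} of a multicurve is the total length of its geodesic components. Say that $c'$ is \emph{smaller} than $c$ if it is shorter, or if it has the same length and more components.

\subsection{Torus}

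Here loops are vectors in $\Z^2$ up to sign, and $c$ is reduced when $\sum_\gamma r(\gamma)\le n$. If $c$ is not reduced, cut one component $\gamma^{r(\gamma)}$ for each $\gamma$ into $r(\gamma)$ copies of $\gamma$, and apply \eqref{pf}. By the triangle inequality each term is $c$ or is smaller, and the terms equal to $c$ have the same sign. So the reduced multicurves span.

Given a relation among reduced $E(c)$, choose a longest term $c$, minimal for dominance among those with its masses. List the vectors $\mu_b^\gamma\gamma$, followed by zeros, as $v_1,\dots,v_n$. Evaluate on the diagonal representations in which $v$ has eigenvalues $z_a^{\pm v}$, where $z_1,\dots,z_n\in(\C^*)^2$. A term of $\Tr(c')$ assigns to each component a sign and an index $a$. Suppose $c'$ is no longer than $c$. Since $\sum|v_a|$ is the length of $c$, such a term can equal $\prod z_a^{v_a}$ only if the components assigned to $a$ all point along $v_a$ and add up to it. So the coefficient of $\prod z_a^{v_a}$ in $E(c')$ vanishes unless $c'$ has the masses of $c$, and in that case it is the product in Proposition \ref{triangular}(b). We conclude as before.

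\subsection{Punctures}

Let $\Sigma$ be closed and hyperbolic. Its area is at least $4\pi$. We will show that the triangles of a clique have area less than $\pi$, so that there is room for a puncture away from any two cliques.

Fix $L>0$, a point $p_0$, and a small $\eps>0$. Let $P\ni p_0$ be a maximal $3\eps$-separated subset of $\Sigma$, and let $\Delta_p$ be the open disk of radius $\eps$ about $p\in P$. For $Q\subset P$, let $\Sigma_Q$ be $\Sigma$ minus the open disks of radius $\eps/2$ about the points of $Q$. On each remaining annulus $\eps/2\le t\le\eps$, replace the metric $dt^2+\sinh^2t\,d\theta^2$ by $dt^2+f(t)^2d\theta^2$. We choose $f$ smooth, with $f''>0$ and $f(t)>\sinh t$ for $t<\eps$, even about $t=\eps/2$, and equal to $\sinh t$ to infinite order at $t=\eps$. Such an $f$ is obtained by adding a convex function to $\sinh t$.

Then $\Sigma_Q$ has negative curvature and geodesic boundary, and its double is smooth. Filling in a puncture $p$ does not increase lengths. It strictly shortens a closed geodesic which meets $\Delta_p$, and leaves the others unchanged. So it never makes a multicurve larger. We write $\Sigma_p$ and $\Sigma_{pq}$ when $Q$ has one or two points.

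\begin{lemma}\label{relations}
Let $Q\neq\emptyset$. For each nonreduced $c$ on $\Sigma_Q$ there is an element $R^Q_c\in I(\Sigma_Q)$ equal to $c$ plus smaller multicurves. Every element of $I(\Sigma_Q)$ is a combination of those $R^Q_c$ for which $c$ is no larger than its largest term.
\end{lemma}

\begin{proof}
The geodesic flow of the double is ergodic \cite{Hopf}, so almost every geodesic of $\Sigma_Q$ runs from boundary to boundary. By Crofton's formula, the length of $c$ is the integral of $i(c,\alpha)$ over these arcs $\alpha$, for a multiple of the Liouville measure. Each essential homotopy class of arcs has positive measure. So if $c'\preceq c$ and their masses differ, then $c'$ is shorter than $c$, by Lemma \ref{order}. The first claim now follows from Proposition \ref{reduce}.

For the second, subtract multiples of the $R^Q_c$ to remove the nonreduced terms, starting with the largest. The remainder is zero by Theorem \ref{main} for $\Sigma_Q$.
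\end{proof}

Any three lines of a clique bound a closed triangle, possibly a point.

\begin{lemma}\label{area}
The union of the triangles of a clique on $\Sigma_Q$ has total absolute curvature less than $\pi$.
\end{lemma}

\begin{proof}
Number and orient the lines $s_1,\dots,s_k$ so that their initial points, followed by their terminal points, occur in cyclic order. A point off the lines has a sequence of signs, recording its side of each $s_i$. For $a<b<c$, the six regions cut out by $s_a,s_b,s_c$ which reach the boundary circle have the six sign patterns with at most one change. So the point lies in the triangle $T_{abc}$ exactly when its signs at $a,b,c$ alternate.

In that case the whole sequence changes sign at least twice. If the second change is from $i$ to $i+1$, the point lies in $T_{1,i,i+1}$. Let $\theta_{ab}\in(0,\pi)$ be the angle between the oriented lines $s_a,s_b$. The triangle $T_{1,i,i+1}$ has angles $\theta_{1i}$, $\theta_{i,i+1}$ and $\pi-\theta_{1,i+1}$. By Gauss--Bonnet its total absolute curvature is $\theta_{1,i+1}-\theta_{1i}-\theta_{i,i+1}$. The sum over $i$ is less than $\theta_{1k}<\pi$.
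\end{proof}

For $|Q|\le1$ and each nonreduced $c$ on $\Sigma_Q$ of length at most $L$, choose a clique of width greater than $n$. Let $C_Q(c)\subset\Sigma$ be the union of the geodesics of $c$, the projected triangles of this clique, and the closed disk $\bar\Delta_p$ if $Q=\{p\}$.

\begin{lemma}\label{room}
If $\bar\Delta_q$ is disjoint from $C_Q(c)$, then the geodesics of $c$ form a nonreduced multicurve of the same length on $\Sigma_{Q\cup\{q\}}$. If $\eps$ is small enough, depending on $\Sigma$ and $L$, then for any two sets $C_Q(c)$ and $C_{Q'}(c')$ there is $q\in P$ with $\bar\Delta_q$ disjoint from both.
\end{lemma}

\begin{proof}
The metric near the geodesics is unchanged. Lift $s_1$ to the universal cover of $\Sigma_{Q\cup\{q\}}$, and lift each $s_i$ through its crossing with $s_1$. The triangle $T_{1ij}$ contains no new puncture, so it lifts, and the lifts of $s_i$ and $s_j$ cross. Thus the clique survives.

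By Lemma \ref{area}, $C_Q(c)$ has hyperbolic area less than $\pi+O(\eps^2)$. Its frontier lies in the geodesics of $c$ and at most one circle $\partial\Delta_p$. Each of these geodesics has hyperbolic length at least $\eps$, so their $4\eps$-neighborhood has area $O(\eps L)$. The $4\eps$-neighborhood of the union of two such sets therefore has area at most $2\pi+O(\eps L+\eps^2)<4\pi$. Take a point outside it, and $q\in P$ within $3\eps$ of that point.
\end{proof}

\subsection{Proof of Theorem \ref{main} in genus at least two}

For each nonreduced $c$ on $\Sigma$ of length at most $L$, choose $p(c)\in P$ whose closed disk is disjoint from $C_\emptyset(c)$. Let $R_c\in I(\Sigma)$ be the image of $R_c^{p(c)}$. It equals $c$ plus smaller multicurves. Since $L$ is arbitrary, the reduced multicurves span $\A_n(\Sigma)$.

Let $G\in I(\Sigma)$ be a combination of reduced multicurves. By Lemma \ref{fill} it is the image of a relation on $\Sigma\setminus\{p_0\}$. Represent the terms of this relation by curves avoiding $p_0$. Choose $L$ larger than their lengths, and then $\eps$ so small that they avoid $\Delta_{p_0}$ and Lemma \ref{room} applies.

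Let $V$ be the span of the $R_c$. Every nonzero element of $V$ has a nonreduced term, so it suffices to prove that $G\in V$. Write $R\equiv R'$ if the images of $R$ and $R'$ in $M(\Sigma)$ agree modulo $V$. By Lemma \ref{relations}, it suffices to show that
$$R^p_c\equiv0\quad\text{for all $p\in P$ and all nonreduced $c$ on $\Sigma_p$ of length at most $L$.}$$
There are finitely many such pairs $(p,c)$. Take a counterexample with $c$ smallest. By Lemma \ref{relations} again,
\begin{equation}\label{induct}
R\equiv0\quad\text{whenever $q\in P$ and all terms of $R\in I(\Sigma_q)$ are smaller than $c$.}
\end{equation}

Suppose that $\bar\Delta_q$ is disjoint from $C_p(c)$. Then $R^{pq}_c$ is defined, and its image in $I(\Sigma_p)$ equals $c$ plus smaller terms. Applying \eqref{induct} to the difference gives
\begin{equation}\label{move}
R^p_c\equiv R^{pq}_c.
\end{equation}
There are two cases.
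\begin{itemize}
\item The geodesics of $c$ meet $\Delta_p$. Choose any such $q$ and fill in $p$. This strictly shortens $c$, so all terms of the image of $R^{pq}_c$ in $I(\Sigma_q)$ are smaller than $c$. By \eqref{induct} and \eqref{move}, $R^p_c\equiv0$.

\item The geodesics of $c$ miss $\Delta_p$. Then they are geodesics of $\Sigma$, and a clique on $\Sigma_p$ maps to a clique on $\Sigma$ of the same width. So $c$ is nonreduced on $\Sigma$; put $p'=p(c)$. Choose $q$ with $\bar\Delta_q$ disjoint from both $C_p(c)$ and $C_{p'}(c)$. The images of $R^{pq}_c$ and $R^{p'q}_c$ in $I(\Sigma_q)$ both equal $c$ plus smaller terms. By \eqref{induct}, and by \eqref{move} for $p$ and $p'$,
$$R^p_c\equiv R^{pq}_c\equiv R^{p'q}_c\equiv R^{p'}_c\equiv0.$$
\end{itemize}
Both cases contradict the choice of $c$. So $G=0$.\qed

\section{Invariants of matrices}\label{matrixsection}

\begin{proof}[Proof of Theorem \ref{matrices}]
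Let $\Sigma$ be the disk with $d$ holes, whose polygon has sides $1,\dots,d,\bar d,\dots,\bar1$ in counterclockwise order. Call a loop \emph{positive} if it is, up to inversion, a word in $g_1,\dots,g_d$ without inverses. Multisets of necklaces are then the multicurves with positive components. The lines through the polygon are the rotations of the primitive words. Their forward endpoints lie beyond the unbarred sides, in the lexicographic order of their futures. Their backward endpoints lie beyond the barred sides, in the opposite of the lexicographic order of their pasts. Since every clique passes through a polygon, the two notions of being reduced agree.

Over $\C$, the invariants are spanned by the $\Tr(c)$ with $c$ positive \cite{Pro}. Use Proposition \ref{reduce} to express the symplectic trace of $c$ by reduced multicurves of no greater degree. By Section \ref{top}, the top degree part of this identity holds at
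$$X_j=\begin{pmatrix}A_j&0\\0&0\end{pmatrix},\qquad X_j^*=\begin{pmatrix}0&0\\0&A_j^t\end{pmatrix},$$
since these matrices have the form \eqref{X}. Here a positive loop $w$ has trace $\tr w(A)$, and every other loop has trace zero. So the reduced positive multicurves span over $\C$.

Now suppose that $\sum a_cE(c)$ vanishes on $n\times n$ matrices over an algebraically closed field, with each $c$ positive and reduced. Divide $B$ into two arcs, the barred and the unbarred sides. Let $\Omega$ have rank at most $2n$ and zero diagonal blocks for these arcs. Its off-diagonal block has rank at most $n$, so $\Omega_{\bar\imath j}=N_iN'_j$ for some $n\times n$ matrices $N_i,N'_j$. Then $\overline E(c)$ is the value of $E(c)$ at $A_j=N'_jN_j$, and so $\sum a_c\overline E(c)$ vanishes at $\Omega$. For positive $c$ all chords of $D(\mu)$ join the two arcs. By Lemma \ref{standard}(b), each such $\phi_c$ annihilates our sum. Proposition \ref{triangular} now shows, as before, that all $a_c$ are zero.

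The reduced $E(c)$ are thus a basis over $\C$ and independent in every characteristic, so they are a basis over $\Z$. Over an infinite field the invariants are spanned by all the $E(c)$, by Donkin's theorem \cite{Don}, and these are integer combinations of the reduced ones.
\end{proof}

We have worked throughout at $q=1$, and our argument for closed surfaces is in characteristic zero. This leaves the following question.

\begin{problem}
Do the reduced multicurves lift to a basis of an integral form of the $U_q(\mathfrak{sp}_{2n})$ skein algebra over $\Z[q^{\pm1}]$, for every surface?
\end{problem}

\end{document}
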